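# Calderón–Zygmund estimates for the $p$-Laplace flux beyond one derivative

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\operatorname{div}(|\nabla u|^{p-2}\nabla u)=\operatorname{div}F$. Balci, Diening and Weimar proved that, in the plane and for $p\ge2$, the flux $|\nabla u|^{p-2}\nabla u$ inherits the $\mathbf B^s_{\rho,q}$ or $\mathbf F^s_{\rho,q}$ regularity of $F$ when $s<1$. We extend their estimate to $s<1+1/\rho$ and show that this threshold is optimal for $p>2$. We also find the optimal planar threshold for $1<p<2$. Our theorem holds in every dimension, and for $\rho\le1$ its threshold is optimal in every dimension and for every $p\neq2$.

## 1. Introduction

Let $d\ge2$, $1<p<\infty$, $p'=p/(p-1)$ and $A(\xi)=|\xi|^{p-2}\xi$. We study scalar weak solutions of
$$\operatorname{div}A(\nabla u)=\operatorname{div}F \tag{1.1}$$
in open subsets of $\mathbb R^d$. We write $B_r=B_r(0)$, and $\langle g\rangle_B$ is the mean of $g$ over $B$.

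### Previous results

* **Order $s<1$.** Balci, Diening and Weimar [BDW, Theorem 4.1] transferred $\mathbf B^s_{\rho,q}$ and $\mathbf F^s_{\rho,q}$ regularity from $F$ to $A(\nabla u)$ for $d=2$, $p\ge2$ and $2(1/\rho-1/p')_+<s<1$. For $d\geq 3$ they need $s$ to be below an unspecified small number. They observed that their planar statement fails for $p<2$.
* **Order $s=1$.** Cianchi and Maz'ya [CM] proved that $\operatorname{div}F\in L^\rho_{\rm loc}$ implies $A(\nabla u)\in W^{1,\rho}_{\rm loc}$ for $\rho=2$. De Filippis, Kuusi and Mingione [DKM] recently proved this, for a more general class of equations, when $1<\rho<2+\sigma_0$. The number $\sigma_0>0$ comes from Gehring's lemma.
* **Order $s>1$.** For $F=0$, $d=2$ and $p>2$, Manfredi, Sobral, Teixeira and Urbano [MSTU] proved uniform higher-order Hölder estimates for the flux. Higher-order Sobolev estimates for $p$ close to $2$ and regular sources are given in [BSV, ISV]. I know of no earlier transfer estimate of order $s>1$ for general $p$.

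### New results

Let $\alpha=\alpha(d,p)$ be the supremum of all $\beta\in(0,1]$ such that every $p$-harmonic function $h$ on an open subset of $\mathbb R^d$ satisfies
$$\nabla h\in C^{0,\beta/(p-1)}_{\rm loc}\quad\text{if }p\ge2,\qquad A(\nabla h)\in C^{0,\beta}_{\rm loc}\quad\text{if }p<2. \tag{1.2}$$
Classical regularity theory gives $\alpha>0$. In the plane,
$$\alpha(2,p)=\min\{1,\eta_p\},\qquad \eta_p=\tfrac16\Big(p+\sqrt{p^2+12p-12}\Big).$$
Indeed, for $p>2$ we have $\eta_p>1$, and the optimal Hölder exponent of $\nabla h$ is $\eta_p/(p-1)$ by Iwaniec and Manfredi [IM]. For $p<2$, the field $A(\nabla h)$ is locally the rotated gradient of a $p'$-harmonic function, and $\eta_{p'}/(p'-1)=\eta_p<1$.

Put $\kappa=\frac{d-2}{d-1}$ and
$$s_*=\begin{cases}1+\dfrac1\rho,&0<\rho\le1,\\[2mm] \min\Big\{1+\dfrac1\rho,\ \alpha+\dfrac{2-\alpha\kappa}{\rho}\Big\},&1<\rho\le\infty.\end{cases}$$

**Theorem 1.** *Let $d\ge2$, $1<p<\infty$, $0<\rho,q\le\infty$ and*
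$$d\Big(\frac1\rho-\frac1{p'}\Big)_+<s<s_*. \tag{1.3}$$
*Let $\mathbb V=\mathbf B^s_{\rho,q}$, or let $\mathbb V=\mathbf F^s_{\rho,q}$ with $\rho<\infty$ and $s>d(1/q-1/p')_+$. If $F\in\mathbb V(B_2)$ and $u\in W^{1,p}(B_2)$ solves (1.1), then $W=A(\nabla u)$ belongs to $\mathbb V(B_1)$, and*
$$\|W-\langle W\rangle_{B_2}\|_{\mathbb V(B_1)}\le C\Big(\|F\|_{\mathbb V(B_2)}+\|W-\langle W\rangle_{B_2}\|_{L^1(B_2)}\Big) \tag{1.4}$$
*with $C=C(d,p,s,\rho,q)$.*

The lower bound in (1.3) is that of [BDW]; it ensures $F\in L^{p'}$. Other balls follow by scaling, and any constant may be subtracted from $F$.

**Theorem 2.** *Let $s>d(1/\rho-1/p')_+$, and let $\mathbb V$ be $\mathbf B^s_{\rho,q}$ or, if $\rho<\infty$, $\mathbf F^s_{\rho,q}$.*

*(a) If $p\ne2$ and $s>1+1/\rho$, then (1.4) fails. More precisely, for $F=(x_1,0,\dots,0)$ there are smooth solutions whose fluxes are bounded in $L^\infty(B_2)$ and unbounded in $\mathbb V(B_1)$.*

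*(b) If $d=2$, $p<2$ and $s>\eta_p+2/\rho$, there is a $p$-harmonic function whose flux is not in $\mathbb V(B_1)$.*

Thus $s_*$ is the exact threshold in each of the following cases.

| Case | Threshold |
|---|---|
| $d=2$, $p>2$, all $\rho$ | $1+1/\rho$ |
| $d=2$, $1<p<2$, all $\rho$ | $\min\{1+1/\rho,\ \eta_p+2/\rho\}$ |
| all $d$, all $p\ne2$, $\rho\le1$ | $1+1/\rho$ |
| all $d$, $p>2$ with $\alpha(d,p)=1$, all $\rho$ | $1+1/\rho$ |

The equality $\alpha(d,p)=1$ follows from the $C^{p'}$-regularity conjecture. The preprints [LL] and [MWZ] prove that conjecture in every dimension for $p>2$ near $2$ and for large $p$, respectively. Our proofs do not use them.

**Corollary 3.** *Let $d=2$, $u\in W^{1,p}_{\rm loc}$ and $\operatorname{div}A(\nabla u)=f$.*

*(a) Let $2\le\rho<\infty$. The implication $f\in L^\rho_{\rm loc}\Rightarrow A(\nabla u)\in W^{1,\rho}_{\rm loc}$ holds for all $p\ge2$. For $p<2$ it holds if and only if $\rho<2/(1-\eta_p)$.*

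*(b) If $p\ge2$, $1<\rho<\infty$ and $0<t<1/\rho$, then $f\in W^{t,\rho}_{\rm loc}$ implies $A(\nabla u)\in W^{1+t,\rho}_{\rm loc}$.*

For the planar $p$-Laplacian, part (a) replaces the bound $2+\sigma_0$ of [DKM] by the optimal one. We do not treat systems or the borderline $s=s_*$ of Theorem 1. For $d\ge3$ we do not claim optimality when $s_*<1+1/\rho$.

### Method

We introduce a nonlinear excess $X$ that dominates polynomial oscillations of the flux. As in [BDW], we separate degenerate balls from nondegenerate ones. On degenerate balls, $X$ need not decay faster than linearly at every point. We prove instead that it decays at every rate below $s_*$ in the $\ell^\rho$ average over sub-balls. Compactness reduces this to equations with polynomial right-hand side, which we treat in three stages: zero, constant, and general polynomial. A sparseness argument then gives the Triebel–Lizorkin estimate.

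## 2. Results that we use

Let $\mathcal P_k$ be the space of polynomial vector fields of degree less than $k$, with $\mathcal P_0=\{0\}$. For $\gamma>0$ put $T_\gamma\xi=|\xi|^{\gamma-1}\xi$. Then $A=T_{p-1}$ and $J:=A^{-1}=T_{p'-1}$.

**(R1) Interior regularity** [DiB, To]. If $h\in W^{1,p}(B)$ and $\operatorname{div}A(\nabla h)=g\in L^\infty(B)$, then $\nabla h$ is locally Hölder continuous. Its local Hölder norms are bounded in terms of $\|\nabla h\|_p$ and $\|g\|_\infty$. Also $A(\nabla h)\in W^{1,2}_{\rm loc}$ by [CM]. If $g$ is smooth, then $h$ is smooth on $\{\nabla h\ne0\}$.

**(R2) Sarsa's theorem** [Sa, Theorem 1.1]. If $h$ is $p$-harmonic, then $|\nabla h|^{(p-2+a)/2}\nabla h\in W^{1,2}_{\rm loc}$ for $a>-1-\frac{p-1}{d-1}$. Equivalently,
$$T_{\tau/2}(A(\nabla h))\in W^{1,2}_{\rm loc}\qquad\text{for every }\tau>\kappa.$$

**(R3) Oscillations** [Tr1, Theorem 2.2.2], [Tr2, §5.2]. Let $B$ be a ball, $1\le w<\infty$, $s>d(1/\rho-1/w)_+$, and let $M>s$ be an integer. Put
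$$\operatorname{osc}^M_wG(x,t)=\inf_{P\in\mathcal P_M}\langle|G-P|^w\rangle_{B\cap B_t(x)}^{1/w}.$$
Then $\mathbf B^s_{\rho,q}(B)$ consists of those $G\in L^{\max\{\rho,w\}}(B)$ for which
$$\|G\|_{L^\rho(B)}+\big\|t^{-s}\operatorname{osc}^M_wG\big\|_{L^q((0,1),dt/t;\,L^\rho(B))}$$
is finite, and this is an equivalent quasi-norm. If also $\rho<\infty$ and $s>d(1/q-1/w)_+$, the same holds for $\mathbf F^s_{\rho,q}(B)$ with the two norms in the last term interchanged.

**(R4) Shifted powers** [DE]. For $a\ge0$ put
$$\Psi_a(t)=(a+t)^{p-2}t^2,\qquad\Phi_a(t)=(a+t)^{p'-2}t^2.$$
Then
$$(A(\xi)-A(\zeta))\cdot(\xi-\zeta)\simeq\Psi_{|\zeta|}(|\xi-\zeta|)\simeq\Phi_{|A(\zeta)|}(|A(\xi)-A(\zeta)|).$$
For $a\in\{0,1\}$ we have Young's inequality $tt'\le\varepsilon\Phi_a(t)+C_\varepsilon\Psi_a(t')$, and the same with $\Phi_a$ and $\Psi_a$ interchanged. There is also $\vartheta\in(0,1)$ such that, for $\frac12\le r\le1$,
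$$\int_{B_r}\Psi_a(|v-\langle v\rangle_{B_r}|)\lesssim\|\Psi_a(|\nabla v|)\|_{L^\vartheta(B_r)}.$$

In Sections 3 and 4, implicit constants depend only on $d$ and $p$.

## 3. The excess

For $W\in L^1(B;\mathbb R^d)$ define
$$E_k=\min_{P\in\mathcal P_k}\langle|W-P|\rangle_B,\qquad N=E_0,\qquad \lambda=\max_{1\le k\le5}\Big(\frac{E_k}{N}\Big)^{1/k},\qquad X=N\lambda^5.$$
If $N=0$, put $\lambda=X=0$. We write $X(B)$ or $X(W,B)$ when needed, and similarly for the other quantities.

**Lemma 4.**

*(a) $E_5\le X\le E_1\le N$.*

*(b) $|X(W,B)-X(\widetilde W,B)|\le9\langle|W-\widetilde W|\rangle_B$.*

*(c) If $B'\subset B$ and the ratio of the radii is $\theta$, then $X(B')\le C_\theta X(B)$. If also $\lambda(B)\le\theta^d/4$, then $N(B')\ge N(B)/2$.*

*Proof.* We have $X=\max_{1\le k\le5}E_k^{5/k}N^{1-5/k}$ and $E_5\le\dots\le E_0$. This gives (a).

For $1\le\gamma\le5$, the partial derivatives of $x^\gamma y^{1-\gamma}$ are bounded by $5$ and $4$ on the convex cone $0\le x\le y$. Each $E_k$ is $1$-Lipschitz for the averaged $L^1$ norm. This gives (b).

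For (c), note that $E_k(B')\le\theta^{-d}E_k(B)$ and $|N(B')-N(B)|\le2\theta^{-d}E_1(B)$. Both claims follow if $\lambda(B)\le\theta^d/4$. Otherwise $X(B')\le\theta^{-d}N(B)\le C_\theta X(B)$. ∎

A *flux* on $B$ is a field $W=A(\nabla u)$ with $u\in W^{1,p}(B)$. Fluxes are preserved by translations, dilations and multiplication by positive constants. For a flux and $1\le m\le5$ define
$$e_m(B)=\min\Big\{\langle|G|^{p'}\rangle_B^{1/p'}:\ \operatorname{div}(W-G)\in\operatorname{div}\mathcal P_m\ \text{ in }B\Big\}.$$
The minimum is attained, since the admissible $G$ form a nonempty closed affine subspace of $L^{p'}$. In the situation of Lemma 4(c), $e_m(B')\le\theta^{-d}e_m(B)$. If (1.1) holds, then
$$e_5(B)\le\min_{P\in\mathcal P_5}\langle|F-P|^{p'}\rangle_B^{1/p'}. \tag{3.1}$$

On $B_1$, for each $P\in\mathcal P_m$ there are $G$ and $\widetilde P\in\mathcal P_m$ with
$$\operatorname{div}(W-P)=\operatorname{div}(G+\widetilde P),\qquad\|G\|_{p'}\lesssim e_m,\qquad\|\widetilde P\|_\infty\lesssim e_m+\|W-P\|_1. \tag{3.2}$$
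Indeed, take the minimizing $G$. The polynomial $\operatorname{div}(W-P-G)$ has norm at most $C\|W-P-G\|_1$ as a functional on $C^1_c(B_1)$. Now apply a fixed linear right inverse of $\operatorname{div}:\mathcal P_m\to\operatorname{div}\mathcal P_m$.

Let $\mathcal M_m(B)$ be the set of fluxes with $e_m(B)=0$; we call them *model fluxes*. For $m=1,2,5$, their divergence is respectively zero, a constant, or a polynomial of degree at most $3$.

## 4. Estimates on one ball

The first lemma is a variant of the reverse Hölder inequality in [DKS].

**Lemma 5.** *Let $W=A(\nabla u)$ and $H=A(\nabla h)$ be fluxes on $B_1$, with $a/2\le|H|\le2a$ for some $a\in\{0,1\}$. If $Z=W-H$ satisfies $\operatorname{div}Z=\operatorname{div}G$ with $G\in L^{p'}$, then*
$$\int_{B_{1/2}}\Phi_a(|Z|)\lesssim\Phi_a(\langle|Z|\rangle_{B_1})+\int_{B_1}\Phi_a(|G|).$$

*Proof.* Put $v=u-h$ and $f=\Phi_a(|Z|)$. By (R4), $f\simeq Z\cdot\nabla v\simeq\Psi_a(|\nabla v|)$. For $\frac12\le r<r'\le1$, test the equation with $\zeta(v-\langle v\rangle_{B_{r'}})$, where $\zeta$ is a cutoff between $B_r$ and $B_{r'}$. The Young and Poincaré inequalities in (R4) give
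$$\int_{B_r}f\le\frac14\int_{B_{r'}}f+C\int_{B_1}\Phi_a(|G|)+C(r'-r)^{-\max\{2,p\}}\|f\|_{L^\vartheta(B_{r'})}.$$
Fix $0<\vartheta_0<\min\{\vartheta,1/2,1/p'\}$. By interpolation between $L^1$ and $L^{\vartheta_0}$, the last term is at most
$$\frac14\int_{B_{r'}}f+C(r'-r)^{-C}\|f\|_{L^{\vartheta_0}(B_1)}.$$
The standard iteration lemma [Gi, Lemma 6.1] yields
$$\int_{B_{1/2}}f\lesssim\int_{B_1}\Phi_a(|G|)+\|f\|_{L^{\vartheta_0}(B_1)}.$$
We may assume $z=\langle|Z|\rangle_{B_1}>0$. Then $f\lesssim\Phi_a(z)(1+|Z|/z)^{\max\{2,p'\}}$, so $\|f\|_{L^{\vartheta_0}}\lesssim\Phi_a(z)$. ∎

**Lemma 6.** *There is a set $\mathcal K_m\subset\mathcal M_m(B_{1/2})$, compact for locally uniform convergence, with the following property. For every flux $W$ on $B_1$ with $N=1$ and $e_m\le1$, there is $H\in\mathcal K_m$ with*
$$\|W-H\|_{L^1(B_{1/2})}\lesssim e_m^{1/\max\{2,p'\}}.$$
*In particular, $W|_{B_{1/2}}\in\mathcal K_m$ if $e_m=0$.*

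*Proof.* Use (3.2) with $P=0$. Lemma 5 with $a=0$ gives $\|W\|_{L^{p'}(B_{1/2})}\lesssim1$. Let $h\in u+W_0^{1,p}(B_{1/2})$ solve $\operatorname{div}A(\nabla h)=\operatorname{div}\widetilde P$, and put $H=A(\nabla h)$. Testing with $u-h$ gives $\|H\|_{p'}\le C_*(d,p)$ and
$$\int_{B_{1/2}}(|W|+|H|)^{p'-2}|W-H|^2\lesssim\int_{B_{1/2}}G\cdot\nabla(u-h)\lesssim e_m.$$
Hölder's inequality gives the stated estimate.

Take $\mathcal K_m=\{H\in\mathcal M_m(B_{1/2}):\|H\|_{p'}\le C_*\}$. The divergences of its elements form a bounded set of polynomials. Hence $\mathcal K_m$ is compact by (R1), the Arzelà–Ascoli theorem and Fatou's lemma. ∎

**Lemma 7.** *There are $\lambda_0,\nu>0$ with the following property. If $W$ is a flux on $B_1$ with $\lambda=\lambda(B_1)\le\lambda_0$, and $B'\subset B_{1/4}$ has radius $\theta$, then*
$$X(B')\le C(\theta^5+\theta^{-d}\lambda^\nu)X(B_1)+C_\theta\, e_5(B_1).$$

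*Proof.* Write $X=X(B_1)$ and $e=e_5(B_1)$. By Lemma 4(c) we may assume $e<X$. Normalize $N=1$, so that $X=\lambda^5$.

Call a smooth field $K$ on $B_1$ *flat* if
$$\big||K|-1\big|\lesssim\lambda,\qquad|D^kK|\lesssim\lambda^k\quad(1\le k\le6).$$
For small $\lambda_0$, the chain rule shows that $A$ and $J$ preserve flatness.

*Step 1: a smooth flux close to $W$.* Let $P\in\mathcal P_5$ attain $E_5$, so $\|W-P\|_1\lesssim X$. For $1\le k\le5$, the averaged $L^1$ distance from $P$ to $\mathcal P_k$ is at most $E_5+E_k\le2\lambda^k$. Also $|\langle|P|\rangle_{B_1}-1|\le X$. By equivalence of norms on polynomials, $P$ is flat. Hence the fourth-degree Taylor polynomial $P_1$ of $J(P)$ at $0$ is flat, and $|P_1-J(P)|\lesssim X$.

Let $\nabla h\in\mathcal P_5$ be a polynomial gradient nearest to $P_1$ in $L^\infty(B_1)$, and put $b=\|P_1-\nabla h\|_\infty$. Constants are gradients, so $b\lesssim\lambda$. Thus $H=A(\nabla h)$ satisfies $\frac12\le|H|\le2$ and $|H-P|\lesssim X+b$.

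Put $Z=W-H$. By (3.2),
$$\operatorname{div}Z=\operatorname{div}(G+\Gamma),\qquad\Gamma=\widetilde P+P-H,\qquad\|G\|_{p'}\lesssim e,\qquad\|\widetilde P\|_\infty\lesssim X.$$
Put $\bar p=\min\{2,p'\}>1$. Lemma 5 and the bound on $H-P$ give
$$\int_{B_{1/2}}\big(\Phi_1(|Z|)+\Phi_1(|W-P|)\big)\lesssim(X+b)^{\bar p}. \tag{4.1}$$

On $\mathcal P_5$, consider two seminorms: the distance to the polynomial gradients, and the norm of the curl as a functional on $C_c^1(B_{1/2})$. They have the same kernel, so they are equivalent. Since $\nabla u$ is curl-free, $b\lesssim\|P_1-\nabla u\|_{L^1(B_{1/2})}$. Moreover,
$$|\nabla u-J(P)|=|J(W)-J(P)|\lesssim|W-P|+\Phi_1(|W-P|).$$
Therefore $b\lesssim X+(X+b)^{\bar p}$. Since $X+b\lesssim\lambda_0$, we can absorb the last term and obtain $b\lesssim X$.

It follows that $\nabla h$ and $H$ are flat and that $\|Z\|_1\lesssim X$. Since $|\Gamma|\lesssim X$ and $|D^6\Gamma|=|D^6H|\lesssim\lambda^6$, interpolation gives $\|\Gamma\|_{C^6(B_1)}\lesssim X$.

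*Step 2: linearization.* Put $v=u-h$, $L=DA(\nabla h(0))$ and $R=Z-L\nabla v$. The constant matrix $L$ is symmetric, with eigenvalues comparable to $1$, and
$$R=-L\big(J(H+Z)-J(H)-DJ(H(0))Z\big).$$
For $1<t<\min\{p,p'\}$, Taylor's formula and the growth of $J$ give
$$|R|\lesssim\lambda|Z|+|Z|^2\mathbf 1_{\{|Z|\le1\}}+|Z|^{\max\{1,p'-1\}}\mathbf 1_{\{|Z|>1\}}\lesssim\lambda|Z|+\Phi_1(|Z|)^{1/t}.$$
By (4.1), $\|Z\|_{L^{p'}(B_{1/2})}\lesssim1$. Fix $t$ so close to $1$ that interpolation with $L^1$ gives $\|Z\|_{L^t(B_{1/2})}\lesssim X^{9/10}$. Since $t<\bar p$, there is $\nu>0$ with
$$\|R\|_{L^t(B_{1/2})}\lesssim X^{11/10}+X^{\bar p/t}\lesssim\lambda^\nu X.$$

Let $v_1\in W^{1,t}_0(B_{1/2})$ solve $\operatorname{div}(L\nabla v_1)=\operatorname{div}(G-R)$. Linear $L^t$ theory gives $\|\nabla v_1\|_t\lesssim e+\lambda^\nu X$. The function $v_0=v-v_1$ solves $\operatorname{div}(L\nabla v_0)=\operatorname{div}\Gamma$, and $\|\nabla v_0\|_{L^1(B_{1/2})}\lesssim X$. Interior Schauder estimates give $\|\nabla v_0\|_{C^5(B_{1/4})}\lesssim X$.

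Put $K=H+L\nabla v_0$. On $B_{1/4}$ we have $|K|\simeq1$ and $|D^kK|\lesssim\lambda^k$ for $1\le k\le5$. Thus $E_k(K,B')\lesssim(\theta\lambda)^k$, and so $X(K,B')\lesssim\theta^5X$. Since $W-K=R+L\nabla v_1$, Lemma 4(b) completes the proof. ∎

For an axis-parallel cube $Q$ of side $\ell(Q)$, let $B_Q$ be the concentric ball of radius $8\sqrt d\,\ell(Q)$. Write $X(Q)=X(B_Q)$, and similarly for the other quantities. Let $\mathcal D_j(Q)$ be the set of the $2^{jd}$ dyadic subcubes of generation $j$. For $Q'\in\mathcal D_j(Q)$ we have $B_{Q'}\subset B_Q$. If $j\ge4$, then $B_{Q'}\subset\frac18B_Q$ and $2B_{Q'}\subset\frac14B_Q$.

**Lemma 8.** *There are $\varepsilon_0\in(0,1)$, $C_0$, and numbers $\delta_k>0$ with the following property. If a flux on $B_Q$ satisfies $X(Q)\le\varepsilon_0N(Q)$ and $e_5(Q)\le\delta_kX(Q)$, then*
$$X(Q')\le C_02^{-4k}X(Q)\qquad\text{for all }Q'\in\mathcal D_k(Q).$$

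*Proof.* By Lemmas 7 and 4(c), we can choose first $\theta=2^{-k_0}$ with $k_0\ge4$, and then $\varepsilon_0$, so that $X(Q)\le\varepsilon_0N(Q)$ implies
$$X(Q')\le\tfrac12\theta^4X(Q)+C_1e_5(Q),\qquad N(Q')\ge\tfrac12N(Q)\qquad(Q'\in\mathcal D_{k_0}(Q)).$$
Choose $\delta_k$ with $C_12^{kd}\delta_k\le\frac122^{-4k}$. Induction on $i$, for $ik_0\le k$, gives
$$X(Q')\le\theta^{4i}X(Q),\qquad N(Q')\ge2^{-i}N(Q)\qquad(Q'\in\mathcal D_{ik_0}(Q)).$$
The induction can continue because these two inequalities imply $X(Q')\le\varepsilon_0N(Q')$. Fewer than $k_0$ generations remain, and Lemma 4(c) covers them. ∎

Call $Q$ *nondegenerate* if $X(Q)\le\varepsilon_0N(Q)$, and *degenerate* otherwise.

## 5. Averaged decay

In Sections 5–7 we fix parameters satisfying (1.3), and constants may depend on them. From $d(1/\rho-1)<s<1+1/\rho$ we get
$$s_*\le1+\frac1\rho<\frac{2d}{d-1}\le4. \tag{5.1}$$

For a cube $Q_0$ define
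$$X_j=\sum_{Q\in\mathcal D_j(Q_0)}X(Q)\mathbf 1_Q,\qquad S_j(Q_0)=|Q_0|^{-1/\rho}\|X_j\|_{L^\rho(Q_0)}.$$
For a family $\mathcal E$ of cubes, define $S_j^{\mathcal E}(Q_0)$ by keeping only the terms with $Q\in\mathcal E$.

**Lemma 9.** *Suppose that*
$$S_k(Q)\le2^{-k\sigma}X(Q) \tag{5.2}$$
*for some fixed $k\geq1$ and every dyadic subcube $Q$ of $Q_0$ that is not in $\mathcal E$. Then, for $\sigma'<\sigma$ and $0<q\le\infty$,*
$$\big\|(2^{j\sigma'}S_j(Q_0))_j\big\|_{\ell^q}\lesssim X(Q_0)+\big\|(2^{j\sigma'}S_j^{\mathcal E}(Q_0))_j\big\|_{\ell^q}.$$

*Proof.* The number $S_{j+k}(Q_0)$ is the $\ell^\rho$ average of $S_k(Q)$ over $Q\in\mathcal D_j(Q_0)$. Put $\mu=\min\{1,\rho\}$. Using Lemma 4(c) on the cubes of $\mathcal E$, we get
$$S_{j+k}^\mu\le2^{-k\sigma\mu}S_j^\mu+C(S_j^{\mathcal E})^\mu.$$
Also $S_j\lesssim X(Q_0)$ for $j<k$. Now iterate, and use that convolution with a decaying geometric sequence is bounded on $\ell^{q/\mu}$. ∎

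Consider the following qualitative property.

> $(\mathrm M_m)$: For every $\sigma<s_*$, every cube $Q_0$ and every $H\in\mathcal M_m(2B_{Q_0})$, one has $S_j(H,Q_0)=O(2^{-j\sigma})$. The constant may depend on $H$.

The next proposition makes it uniform and stable under perturbation. The compactness device of using finitely many scales also appears in [MSTU].

**Proposition 10.** *Assume $(\mathrm M_m)$ and let $0<\sigma<s_*$. There are $k\ge4$ and $\delta>0$ such that (5.2) holds for every cube $Q$ and every flux on $B_Q$ with*
$$e_5(Q)\le\delta X(Q),\qquad e_m(Q)\le\delta N(Q).$$
*If $Q$ is also nondegenerate, then $X(Q')\le2^{-k\sigma}X(Q)$ for every $Q'\in\mathcal D_k(Q)$.*

*Proof.* Fix $\sigma_1\in(\sigma,s_*)$, and normalize $B_Q=B_1$.

*Step 1: uniformity for model fluxes.* Let $H\in\mathcal K_m$. Apply $(\mathrm M_m)$, with an exponent above $\sigma_1$, on the cubes of $\mathcal D_4(Q)$. This gives $i\ge4$ with $S_i(H,Q)<\varepsilon_02^{-i\sigma_1}$. By Lemma 4(b) this is an open condition on $H$. By compactness, finitely many values of $i$ suffice for all of $\mathcal K_m$.

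Consequently there is $k_1$ such that every $H\in\mathcal M_m(B_Q)$ satisfies
$$S_i(H,Q)\le2^{-i\sigma_1}X(H,Q)\qquad\text{for some }1\le i\le k_1. \tag{5.3}$$
Indeed, if $Q$ is degenerate, normalize $N(Q)=1$; then $X(Q)>\varepsilon_0$ and $H|_{B_{1/2}}\in\mathcal K_m$. If $Q$ is nondegenerate, use Lemma 8 and $\sigma_1<4$. By scaling, (5.3) holds on every cube.

We claim that, for all cubes and all $H\in\mathcal M_m(B_Q)$,
$$S_j(H,Q)\le C_22^{-j\sigma_1}X(H,Q)\qquad(j\ge0). \tag{5.4}$$
Choose $C_2$ by Lemma 4(c) so that this holds for $j\le k_1$. For $j>k_1$, take $i$ from (5.3). The induction hypothesis on the cubes of $\mathcal D_i(Q)$ gives $S_j\le C_22^{-(j-i)\sigma_1}S_i$. This proves (5.4).

Applying (5.4) on the cubes of $\mathcal D_4(Q)$, we obtain $S_k(H,Q)\le C_32^{-k\sigma_1}$ for all $H\in\mathcal K_m$ and $k\ge4$.

*Step 2: perturbation.* Choose $k\ge4$ with
$$C_32^{-k\sigma_1}\le\tfrac12\varepsilon_02^{-k\sigma},\qquad C_02^{-4k}\le2^{-k\sigma}.$$
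For nondegenerate $Q$, the claims follow from Lemma 8 if $\delta\le\delta_k$. For degenerate $Q$, normalize $N(Q)=1$. Lemmas 6 and 4(b) give
$$S_k(W,Q)\le\tfrac12\varepsilon_02^{-k\sigma}+C2^{kd}\delta^{1/\max\{2,p'\}}.$$
For small $\delta$ this is at most $\varepsilon_02^{-k\sigma}\le2^{-k\sigma}X(Q)$. ∎

## 6. The model fluxes

**Proposition 11.** *Properties $(\mathrm M_1)$, $(\mathrm M_2)$ and $(\mathrm M_5)$ hold.*

*Proof.* Fix $\sigma'<s_*$ and a positive $\sigma\in(\sigma',s_*)$. Let $H=A(\nabla h)$ be a model flux on $2B_{Q_0}$, and put $g=\operatorname{div}H$. In this proof constants may depend on $H$ and $Q_0$, and $r=2^{-j}$. Note that $e_5=0$ on every ball.

By Lemma 9 with $q=\infty$, it suffices to find a family $\mathcal E$ such that (5.2) holds outside $\mathcal E$ and
$$S_j^{\mathcal E}(Q_0)\lesssim r^{\sigma'}. \tag{6.1}$$
Write $\mathcal E_j=\mathcal E\cap\mathcal D_j(Q_0)$.

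**Step 1: $g=0$.** Choose $k\ge4$ with $C_02^{-4k}\le2^{-k\sigma}$. Let $\mathcal E$ consist of those $Q$ for which some $Q'\in\mathcal D_k(Q)$ has $X(Q')>2^{-k\sigma}X(Q)$. By Lemma 8, every such $Q$ is degenerate. Hence
$$E_1(H,\tfrac14B_Q)\gtrsim E_1(Q')\ge X(Q')\gtrsim N(Q).$$
By Lemma 6 we also have $\sup_{\frac14B_Q}|H|\lesssim N(Q)$. It follows that, for each $\gamma>0$,
$$N(Q)^\gamma\le C_\gamma\,E_1(T_\gamma H,B_Q)\qquad(Q\in\mathcal E). \tag{6.2}$$
To see this, normalize $N(Q)=1$ and put $c=\langle T_\gamma H\rangle_{\frac14B_Q}$. The map $T_{1/\gamma}$ is Hölder continuous on bounded sets, with exponent $\min\{1,1/\gamma\}$. Therefore
$$1\lesssim\langle|H-T_{1/\gamma}c|\rangle_{\frac14B_Q}\lesssim\langle|T_\gamma H-c|\rangle_{\frac14B_Q}^{\min\{1,1/\gamma\}},$$
which gives (6.2).

Use (6.2) and (1.2), with $\gamma=1/(p-1)$ if $p\ge2$ and $\gamma=1$ if $p<2$. For every $0<\beta<\alpha$ we obtain
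$$N(Q)\lesssim r^\beta\qquad(Q\in\mathcal E_j). \tag{6.3}$$
Next use (6.2) with $\gamma=\tau/2$, where $\tau>\kappa$. Poincaré's inequality, bounded overlap of the balls, and (R2) give
$$\sum_{Q\in\mathcal E_j}|Q|N(Q)^\tau\lesssim r^2\int_{B_{Q_0}}|D(T_{\tau/2}H)|^2\lesssim r^2. \tag{6.4}$$

If $\rho>1$, take $\kappa<\tau<1$. Since $X\le N$, (6.3) and (6.4) give $S_j^{\mathcal E}\lesssim r^{\beta+(2-\beta\tau)/\rho}$. This proves (6.1) for $\beta$ near $\alpha$ and $\tau$ near $\kappa$.

If $\rho\le1$, take $\tau=2/s_*=2\rho/(1+\rho)\ge\rho$. By (5.1), $\tau>(d-1)/d>\kappa$. Hölder's inequality and (6.4) give $S_j^{\mathcal E}\lesssim r^{2/\tau}=r^{s_*}$. Thus $(\mathrm M_1)$ holds.

**Step 2: $g$ is a nonzero constant.** We first prove
$$|\{x\in Q_0:|H(x)|<y\}|\lesssim y\qquad(y>0). \tag{6.5}$$
This is a weak-type version of an estimate of Damascelli and Sciunzi [DS].

We have $H\in W^{1,2}_{\rm loc}$, so $DH=0$ almost everywhere on $\{H=0\}$. As $g\ne0$, that set is null. On $\{H\ne0\}$ the function $h$ is smooth. There $\operatorname{div}\partial_iH=0$ and $\partial_iH=DA(\nabla h)\nabla h_i$, where $h_i=\partial_ih$.

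Take $0\le\zeta\in C_c^\infty(2B_{Q_0})$ with $\zeta=1$ on $Q_0$. For $0<t'<t$, test this equation with
$$\zeta\operatorname{sgn}(h_i)\big(\min\{|h_i|,t\}-t'\big)_+.$$
This is a Lipschitz function with compact support in $\{H\ne0\}$. We obtain
$$\int_{Q_0\cap\{t'<|h_i|<t\}}|\nabla h|^{p-2}|\nabla h_i|^2\lesssim t\int|DH||\nabla\zeta|\lesssim t.$$
Let $t'\downarrow0$ and sum over $i$. Since $\nabla h_i=0$ almost everywhere on $\{h_i=0,\ H\ne0\}$, we get
$$\int_{Q_0\cap\{0<|\nabla h|<t\}}|\nabla h|^{p-2}|D^2h|^2\lesssim t.$$
Because $|g|\lesssim|\nabla h|^{p-2}|D^2h|$, the integrand is at least $c|\nabla h|^{2-p}$. Hence $|Q_0\cap\{t/2\le|\nabla h|<t\}|\lesssim t^{p-1}$. Summing over dyadic levels proves (6.5).

By Step 1, Proposition 10 applies with $m=1$. It gives (5.2) outside
$$\mathcal E=\{Q:e_1(Q)>\delta N(Q)\}.$$
Since $g$ is constant, $e_1(Q)\lesssim r$. Thus $N(Q)\lesssim r$ for $Q\in\mathcal E_j$. By Chebyshev's inequality, $|H|<Cr$ on at least half of each such cube. By (6.5), these cubes have total measure $O(r)$. Therefore $S_j^{\mathcal E}\lesssim r^{1+1/\rho}$, and $(\mathrm M_2)$ holds.

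**Step 3: $g$ is a nonconstant polynomial of degree at most $3$.** Proposition 10 now applies with $m=2$. It gives (5.2) outside
$$\mathcal E=\{Q:e_2(Q)>\delta N(Q)\}.$$
For $Q\in\mathcal E_j$,
$$r\sup_{B_Q}|g|\lesssim N(Q)\lesssim e_2(Q)\lesssim r^2\sup_{B_Q}|\nabla g|. \tag{6.6}$$
The first inequality follows by testing $\operatorname{div}H=g$ and using equivalence of norms on polynomials. For the last, subtract from $g$ its value at the centre and take a primitive in $x_1$.

Put $\omega=(|\nabla g|/|g|)^{2/3}$. For polynomials of bounded degree, $\langle|\nabla g|^{2/3}\rangle_Q\gtrsim\sup_{B_Q}|\nabla g|^{2/3}$. So (6.6) gives $\langle\omega\rangle_Q\gtrsim r^{-2/3}$ for $Q\in\mathcal E_j$.

On the other hand, $\omega\in L^1(Q_0)$. Indeed, on almost every line parallel to the $x_i$-axis, $\partial_ig/g$ is a sum of at most three terms $(x_i-z)^{-1}$ with $z\in\mathbb C$. The integral of $|x_i-z|^{-2/3}$ over a fixed interval is bounded uniformly in $z$.

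Thus the cubes of $\mathcal E_j$ have total measure $O(r^{2/3})$, and $N(Q)\lesssim r^2$ on them. Since $1/\rho<3$ by (5.1),
$$S_j^{\mathcal E}\lesssim r^{2+2/(3\rho)}\le r^{1+1/\rho}.$$
This proves $(\mathrm M_5)$. ∎

## 7. Proof of Theorem 1

Fix $\sigma\in(s,s_*)$, and take $k,\delta$ from Proposition 10 with $m=5$. We are free to decrease $\delta$. Let $W$ be a flux on $B_{Q_0}$, and put
$$f_j=\sum_{Q\in\mathcal D_j(Q_0)}e_5(Q)\mathbf 1_Q.$$
Call $Q$ *forced* if $e_5(Q)>\delta X(Q)$. Since $X\le N$, (5.2) holds for every cube that is not forced.

### 7.1. The discrete Besov estimate

Apply Lemma 9 with $\mathcal E$ the family of forced cubes. It gives
$$\|(2^{js}X_j)_j\|_{\ell^q(L^\rho(Q_0))}\lesssim|Q_0|^{1/\rho}X(Q_0)+\|(2^{js}f_j)_j\|_{\ell^q(L^\rho(Q_0))}. \tag{7.1}$$

### 7.2. The discrete Triebel–Lizorkin estimate

Let $\rho<\infty$. We prove
$$\|(2^{js}X_j)_j\|_{L^\rho(Q_0;\ell^q)}\lesssim|Q_0|^{1/\rho}X(Q_0)+\|(2^{js}f_j)_j\|_{L^\rho(Q_0;\ell^q)}. \tag{7.2}$$
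By Lemma 4(c), it suffices to consider generations $j$ divisible by $k$. In this subsection all cubes belong to those generations, and the *children* of $Q$ are the elements of $\mathcal D_k(Q)$.

Let $\mathcal S$ be the family of cubes $Q$ that are not forced and have a child $Q'$ with $X(Q')>2^{-k\sigma}X(Q)$. By Proposition 10, every cube in $\mathcal S$ is degenerate.

**Claim.** *If $\delta$ is small enough, there are sets $U_Q\subset B_Q$, for $Q\in\mathcal S$, with $|U_Q|\simeq|Q|$ and $\sum_{Q\in\mathcal S}\mathbf 1_{U_Q}\lesssim1$.*

Normalize $B_Q=B_1$ and $N(Q)=1$. Some child has $N(Q')\ge X(Q')>2c_0$, where $c_0=\frac12\varepsilon_02^{-k\sigma}$. Take $H\in\mathcal K_5$ from Lemma 6. For small $\delta$, there is $z\in B_{Q'}\subset B_{1/8}$ with $|H(z)|\ge c_0$.

Put $c_1=\varepsilon_0c_0/4$. By equicontinuity of $\mathcal K_5$, there is a fixed $r_0\in(0,1/24)$ with $|H-H(z)|\le c_1$ on $B_{3r_0}(z)$. Let $\mathsf M$ be the uncentred maximal operator over balls, and set
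$$U_Q=\{x\in B_{r_0}(z):\mathsf M(\mathbf 1_{B_{1/2}}|W-H|)(x)\le c_1\}.$$
For small $\delta$, the weak $(1,1)$ inequality gives $|U_Q|\ge\frac12|B_{r_0}|$.

If a ball $B'$ of radius at most $r_0$ meets $U_Q$, then $\langle|W-H(z)|\rangle_{B'}\le2c_1$. Hence $N(B')\ge c_0/2$ and $X(B')\le2c_1\le\varepsilon_0N(B')$. So $B'$ is not the ball of a degenerate cube.

It follows that if $Q,R\in\mathcal S$ and $U_Q\cap U_R\ne\emptyset$, then $r_0<\ell(R)/\ell(Q)<1/r_0$. The balls of one generation have bounded overlap, so the claim follows.

The claim has two consequences. First, $\sum_{R\in\mathcal S,\,R\subset Q}|R|\lesssim|Q|$ for every $Q$. Apply this to the maximal cubes in each level set of a function $\varphi\ge0$, and integrate over the levels. This gives
$$\sum_{R\in\mathcal S}|R|\inf_R\varphi\lesssim\int_{Q_0}\varphi. \tag{7.3}$$
Second, $\mathbf 1_Q\lesssim(\mathsf M\mathbf 1_{U_Q})^{1/t}$ for a fixed $0<t<\min\{\rho,q\}$. The Fefferman–Stein inequality [FS] says that $\mathsf M$ is bounded on $L^{\rho/t}(\ell^{q/t})$. Together with bounded overlap it gives, for any numbers $a_Q\ge0$,
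$$\|(a_Q\mathbf 1_Q)_{Q\in\mathcal S}\|_{L^\rho(\ell^q)}^\rho\lesssim\|(a_Q\mathbf 1_{U_Q})_{Q\in\mathcal S}\|_{L^\rho(\ell^q)}^\rho\lesssim\sum_{Q\in\mathcal S}|Q|a_Q^\rho. \tag{7.4}$$

For $Q\in\mathcal D_j(Q_0)$ put $Y(Q)=2^{js}X(Q)$ and $y(Q)=2^{js}e_5(Q)$. Also put $y^*=\sup_j2^{js}f_j$ and $\theta=2^{-k(\sigma-s)}<1$. For the children $Q'$ of $Q$, Lemma 4(c) and (5.2) give
$$Y(Q')\le\max\{\theta Y(Q),Cy(Q)\}\qquad\text{if }Q\notin\mathcal S, \tag{7.5}$$
$$Y(Q')\le CY(Q),\qquad\sum_{Q'}|Q'|Y(Q')^\rho\le\theta^\rho|Q|Y(Q)^\rho\qquad\text{if }Q\in\mathcal S. \tag{7.6}$$

Let $R\in\mathcal S$. If $R$ has a strict ancestor in $\mathcal S$, take the smallest one and let $R^*$ be its child containing $R$. Otherwise put $R^*=Q_0$. Iterating (7.5) gives
$$Y(R)\le\max\{Y(R^*),C\inf_Ry^*\}.$$
Distinct cubes $R$ with the same $R^*$ are disjoint.

Let $\Sigma_n$ be the sum of $|R|Y(R)^\rho$ over the cubes of $\mathcal S$ of generation at most $n$. By (7.6) and (7.3),
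$$\Sigma_n\le|Q_0|X(Q_0)^\rho+\theta^\rho\Sigma_n+C\int_{Q_0}(y^*)^\rho.$$
Since $\Sigma_n$ is finite, we can absorb the middle term. Letting $n\to\infty$ gives
$$\sum_{R\in\mathcal S}|R|Y(R)^\rho\lesssim|Q_0|X(Q_0)^\rho+\|y^*\|_\rho^\rho. \tag{7.7}$$

Finally, iterate (7.5) and the first inequality of (7.6) along the cubes containing a point $x$. This gives
$$\|(Y(Q))_{Q\ni x}\|_{\ell^q}\lesssim X(Q_0)+\|(y(Q))_{Q\ni x}\|_{\ell^q}+\|(Y(Q)\mathbf 1_Q(x))_{Q\in\mathcal S}\|_{\ell^q}.$$
Take $L^\rho$ norms, and use (7.4), (7.7) and $y^*\le\|(2^{js}f_j)_j\|_{\ell^q}$. This proves (7.2).

### 7.3. Conclusion

Put $c=\langle W\rangle_{B_2}$ and $I=\|W-c\|_{L^1(B_2)}$. Cover $B_1$ by finitely many cubes $Q_0$ that meet $B_1$ and whose balls have radius $1/8$. Then $X(Q_0)\le E_1(Q_0)\lesssim I$.

Put $r_j=2^{-j-3}$. We take oscillations of $W$ relative to $B_1$ and those of $F$ relative to $B_2$. Lemma 4(a) and (3.1) give
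$$\operatorname{osc}^5_1W(x,t)\lesssim X_j(x)\qquad(x\in Q_0\cap B_1,\ r_j/4\le t\le r_j/2),$$
$$f_j(x)\lesssim\operatorname{osc}^5_{p'}F(x,t)\qquad(x\in Q_0,\ 2r_j\le t\le4r_j).$$
For $t\ge1/32$ we have $\operatorname{osc}_1^5W(x,t)\lesssim I$. Now use (7.1) or (7.2), and (R3) for $F$ with $w=p'$. This bounds the oscillation term of $W$ by the right-hand side of (1.4).

It remains to bound $\|W-c\|_{L^\rho(B_1)}$. Let $P_Q\in\mathcal P_5$ attain $E_5(Q)$. By equivalence of norms on polynomials,
$$\sup_{Q_0}|P_{Q_0}-c|\lesssim I,\qquad \sup_{Q'}|P_{Q'}-P_Q|\lesssim X(Q)\quad(Q'\in\mathcal D_1(Q)).$$
At a Lebesgue point $x$ of $W$, we have $|P_Q(x)-W(x)|\lesssim\langle|W-W(x)|\rangle_{B_Q}\to0$ as $Q$ shrinks to $x$. Hence $|W-c|\lesssim I+\sum_jX_j$ almost everywhere in $Q_0$. Since $s>0$,
$$\|W-c\|_{L^\rho(Q_0)}\lesssim I+\sup_j2^{js}\|X_j\|_{L^\rho(Q_0)},$$
and the right-hand side has already been bounded. Now (R3) with $w=1$ gives $W\in\mathbb V(B_1)$ and (1.4). ∎

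## 8. Proofs of Theorem 2 and Corollary 3

*Proof of Theorem 2.* Since $\mathbb V\hookrightarrow\mathbf B^s_{\rho,\infty}$, it suffices to consider the latter space. We use (R3) with $w=1$ and an integer $M>s$.

(a) The map $y\mapsto(1+y^2)^{(p-2)/2}y$ is an analytic diffeomorphism of $\mathbb R$. Let $\phi'$ be its inverse, and put $u(x)=\phi(x_1)+x_2$. Then
$$W=A(\nabla u)=(x_1,\psi(x_1),0,\dots,0),\qquad\psi=(1+(\phi')^2)^{(p-2)/2}.$$
The function $\psi$ is analytic, and $\psi(t)\sim|t|^{(p-2)/(p-1)}$ as $|t|\to\infty$. This exponent is nonzero and less than $1$. Hence $\psi$ is not a polynomial on any interval, and $|\psi(t)|\lesssim1+|t|$.

The function $u_\varepsilon(x)=\varepsilon^{p'}u(x/\varepsilon)$ has flux $W_\varepsilon(x)=\varepsilon W(x/\varepsilon)$. These fluxes have divergence $1$ and are uniformly bounded on $B_2$ for $0<\varepsilon<1/6$. By scaling,
$$\operatorname{osc}_1^MW_\varepsilon(x,t)\gtrsim\varepsilon\qquad\text{if }|x|\le\tfrac12,\quad|x_1|\le\varepsilon,\quad2\varepsilon\le t\le3\varepsilon.$$
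Therefore $\|W_\varepsilon\|_{\mathbf B^s_{\rho,\infty}(B_1)}\gtrsim\varepsilon^{1+1/\rho-s}$, which tends to infinity as $\varepsilon\to0$.

(b) This is the obstruction noted in [BDW, §2.6]. There is a nonzero $p$-harmonic function on $\mathbb R^2$ that is homogeneous of degree $1+\eta_p/(p-1)$; see [Ar, IM]. Its flux $H$ is homogeneous of degree $\eta_p\in(0,1)$, so it is not a polynomial near $0$. By scaling, $\operatorname{osc}_1^MH(x,t)\gtrsim t^{\eta_p}$ for $|x|\le t/2$ and $t<1/2$. Hence
$$t^{-s}\|\operatorname{osc}_1^MH(\cdot,t)\|_{L^\rho(B_1)}\gtrsim t^{\eta_p+2/\rho-s},$$
which is unbounded as $t\to0$. ∎

*Proof of Corollary 3.* Cut off $f$, and let $F$ be the gradient of the Newtonian potential of the result, so that $\operatorname{div}F=f$ locally. Linear theory gives $F\in W^{1,\rho}_{\rm loc}$ in (a) and $F\in W^{1+t,\rho}_{\rm loc}$ in (b).

Apply Theorem 1 with $W^{1,\rho}=\mathbf F^1_{\rho,2}$ and $W^{1+t,\rho}=\mathbf B^{1+t}_{\rho,\rho}$. The lower bounds on $s$ hold in the stated ranges. For $p\ge2$ we have $s_*=1+1/\rho$. For $p<2$, the condition $1<s_*$ is equivalent to $\rho<2/(1-\eta_p)$.

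If $p<2$ and $\rho\ge2/(1-\eta_p)$, take the homogeneous flux $H$ from the proof of Theorem 2(b). Its radial derivative $\eta_pH/|x|$ is not in $L^\rho$ near the origin, although $f=0$. ∎

## References

[Ar] G. Aronsson, *On certain p-harmonic functions in the plane*, Manuscripta Math. 61 (1988).

[BDW] A. Kh. Balci, L. Diening, M. Weimar, *Higher order Calderón–Zygmund estimates for the p-Laplace equation*, J. Differential Equations 268 (2020); arXiv:1904.03388.

[BSV] D. Baratta, B. Sciunzi, D. Vuono, *Third order estimates and the regularity of the stress field for solutions to p-Laplace equations*, arXiv:2402.17566.

[CM] A. Cianchi, V. Maz'ya, *Second-order two-sided estimates in nonlinear elliptic problems*, Arch. Ration. Mech. Anal. 229 (2018).

[DE] L. Diening, F. Ettwein, *Fractional estimates for non-differentiable elliptic systems with general growth*, Forum Math. 20 (2008).

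[DiB] E. DiBenedetto, *$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations*, Nonlinear Anal. 7 (1983).

[DKM] C. De Filippis, T. Kuusi, G. Mingione, *Nonlinear Calderón–Zygmund theorems*, arXiv:2612.00590.

[DKS] L. Diening, P. Kaplický, S. Schwarzacher, *BMO estimates for the p-Laplacian*, Nonlinear Anal. 75 (2012).

[DS] L. Damascelli, B. Sciunzi, *Regularity, monotonicity and symmetry of positive solutions of m-Laplace equations*, J. Differential Equations 206 (2004).

[FS] C. Fefferman, E. M. Stein, *Some maximal inequalities*, Amer. J. Math. 93 (1971).

[Gi] E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.

[IM] T. Iwaniec, J. J. Manfredi, *Regularity of p-harmonic functions on the plane*, Rev. Mat. Iberoamericana 5 (1989).

[ISV] F. Iandoli, G. Spadaro, D. Vuono, *Local bounds for nonlinear higher-order vector fields for the p-Laplace equation*, arXiv:2602.01926.

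[LL] S.-C. Lee, T. Lee, *The $C^{p'}$-regularity conjecture near $p=2$*, arXiv:2609.09966.

[MSTU] J. J. Manfredi, A. Sobral, E. V. Teixeira, J. M. Urbano, *Higher-order estimates for p-harmonic functions in the plane*, arXiv:2611.24842.

[MWZ] D. Ma, P. Wang, H. Zhu, *The $C^{p'}$-regularity conjecture at large exponents*, arXiv:2612.05326.

[Sa] S. Sarsa, *Note on an elementary inequality and its application to the regularity of p-harmonic functions*, Ann. Fenn. Math. 47 (2022); arXiv:2009.10102.

[To] P. Tolksdorf, *Regularity for a more general class of quasilinear elliptic equations*, J. Differential Equations 51 (1984).

[Tr1] H. Triebel, *Local approximation spaces*, Z. Anal. Anwendungen 8 (1989).

[Tr2] H. Triebel, *Theory of Function Spaces II*, Birkhäuser, 1992.
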